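\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}

\begin{document}

\title[Dense orbits and backward orbits]
{Zariski dense orbits of rational self-maps from backward orbits over finite fields}
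\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a dominant rational self-map of a variety of any dimension in characteristic zero. We prove the Zariski dense orbit conjecture for $f$ whenever some reduction of $f$ to a finite field has an isolated periodic point whose backward orbit has closure of codimension at most two. It follows that every skew product of H\'enon maps over a polarized endomorphism has a Zariski dense orbit.

The proof starts from a fact valid for every $f$: some algebraic point has a totally invariant orbit closure. Under a condition on one reduction, we prove this also for separable maps over function fields of positive characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field $k$ is algebraically closed and is not algebraic over a finite field. Its characteristic is zero unless we say otherwise. Let $f$ be a dominant rational self-map of a variety $X$ of dimension $n\ge1$. The {\it Zariski dense orbit conjecture} predicts that either $f$ leaves a non-constant rational function invariant, or some point of $X(k)$ has a well-defined and Zariski dense forward orbit. It was posed by S.-W.~Zhang \cite{Zh} for polarized endomorphisms, and in general by Amerik, Bogomolov and Rovinsky \cite{ABR} and by Medvedev and Scanlon \cite{MS}. It holds for uncountable $k$ (cf.~\cite{AC}), so the difficulty lies in fields such as $\overline{\mathbb{Q}}$.

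Recall that a surjective endomorphism $f$ of a projective variety is {\it $q$-polarized} if $f^*H\sim qH$ with $H$ ample and $q>1$, and {\it int-amplified} if $f^*H-H$ is ample for some ample $H$. For such maps, Meng and Zhang derive their structure theorems from the finiteness of totally periodic subvarieties \cite[Proposition 3.6]{MZ}. That is a statement about backward orbits. The conjecture is about forward orbits, and periodic subvarieties are far more numerous than totally periodic ones. In this paper we pass from backward orbits to forward orbits, for arbitrary rational maps.

After shrinking $X$, we view $f$ as a finite \'etale morphism $U\to V$ between dense open subsets of $X$. A {\it good reduction} $\bar f:\bar U\to\bar V$ is a specialization of this morphism to a finite field $F$; see Definition \ref{def-model}. For a periodic point $o$ of $\bar f$, let $d(o)$ be the dimension of the Zariski closure of its backward orbit $\bigcup_{m\ge0}\bar f^{-m}(o)$. We call $o$ {\it isolated} if it is an isolated fixed point of each iterate of $\bar f$ that fixes it.

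Our main result is Theorem \ref{main-back}. It needs no hypothesis on the singularities of $X$, the indeterminacy of $f$, or the dynamical degrees.

\begin{theorem}\label{main-back}
Let $f$ be a dominant rational self-map of a variety $X$ of dimension $n$, and let $o$ be a periodic point of a good reduction of $f$. Then:
\begin{itemize}
\item[(1)] The points of $X(k)$ whose orbit is well defined and has closure of dimension at least $d(o)$ are Zariski dense. In particular, $f$ has a Zariski dense orbit if $d(o)=n$.
\item[(2)] If $o$ is isolated and $d(o)<n$, the same holds with $d(o)+1$ in place of $d(o)$.
\item[(3)] The Zariski dense orbit conjecture holds for $f$ if $d(o)\ge n-1$, or if $d(o)=n-2$ and $o$ is isolated.
\end{itemize}
\end{theorem}

The next theorem is an application of the codimension two case. A {\it H\'enon map} over a field is a non-empty composition of maps
\begin{equation}\label{eq-henon}
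(u,v)\mapsto (v,\,P(v)-au),\qquad \deg P\ge2,\quad a\ne0 .
\end{equation}

\begin{theorem}\label{main-henon}
Let $g$ be a polarized endomorphism of a projective variety $Y$ of positive dimension, and let $h$ be a H\'enon map over the function field $k(Y)$. Then the rational self-map
$$f(b,z)=(g(b),\,h_b(z))$$
of $Y\times\A^2$ has a Zariski dense orbit.
\end{theorem}

These maps may have a Zariski dense family of totally invariant subvarieties. For instance, if $h$ does not depend on $b$, then $Y\times\Pi$ is totally invariant for every periodic orbit $\Pi$ of $h$. So no finiteness statement of the kind in \cite{MZ} is available for them.

We call a closed subset $Z\subseteq X$ {\it totally invariant} if all its components meet $U\cap V$ and $f^{-1}(Z\cap V)=Z\cap U$. The following result is the first step towards Theorem \ref{main-back}. Case (2) allows non-isotrivial maps over global function fields.

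\begin{theorem}\label{main-total}
Let $f$ be a separable dominant rational self-map of a variety $X$, in any characteristic. Assume one of the following.
\begin{itemize}
\item[(1)] $k$ has characteristic zero.
\item[(2)] Some good reduction has a point $w\in\bar V(F)$ such that $\bar f^{\ell}(w)$ is defined and is a fixed point for some $\ell\ge1$, and the $F$-scheme $\bar f^{-1}(w)$ is connected.
\end{itemize}
Then there is a Zariski dense set of points $y\in X(k)$ whose orbit lies in $U\cap V$ and has totally invariant closure.
\end{theorem}

\begin{corollary}\label{main-cor}
The map $f$ has a Zariski dense orbit in each of the following cases.
\begin{itemize}
\item[(1)] $f$ is a separable int-amplified endomorphism of a projective variety, and one of the two assumptions of Theorem \ref{main-total} holds.
\item[(2)] $k$ has characteristic zero, and some good reduction has a periodic point $o$ of period $r$ with infinite backward orbit, such that the characteristic polynomial of $d_o(\bar f^r)$ is irreducible over $F$.
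\end{itemize}
\end{corollary}

\begin{remark}
We do not prove the conjecture in general. If $f$ is birational, then $d(o)=0$ and Theorem \ref{main-back}(3) only reaches surfaces. Taking $d(o)=0$ also shows that any extension of (3) to codimension $c$ must treat birational maps in dimension $c$. In positive characteristic we are unable to remove the assumption on $w$ in Theorem \ref{main-total}(2).
\end{remark}

\par\vskip 1pc
{\bf Relation to earlier work.}
The conjecture is known for split polynomial maps \cite{MS}, for birational maps of surfaces \cite{Xi15}, for endomorphisms of smooth projective surfaces \cite{Xi25}, and for birational maps of threefolds with first dynamical degree greater than one \cite{MX}. In all dimensions it is known when there is a fixed point with multiplicatively independent eigenvalues \cite{ABR}.

We borrow several ideas. Amerik \cite{Am} used a theorem of Hrushovski to find a residue disc on which a rational map can be iterated. Bell, Ghioca and Tucker \cite{BGT} used $p$-adic interpolation on such a disc to bound the periods of subvarieties. Invariant hypersurfaces are handled by a theorem of Cantat \cite{Ca}, and the count of preimages in Lemma \ref{lem-count} follows Briend and Duval \cite{BD}.

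To these we add three steps. Hilbert's irreducibility theorem makes an orbit closure totally invariant once its period is bounded. In positive characteristic, where we have no such bound, an induction around the cycle of components replaces it. Finally, total invariance makes an integral model of the orbit closure look the same at all points of the backward orbit of $o$. In the critical dimension this forces its normalization to be smooth there, and produces a periodic point of bounded period (Proposition \ref{prop-finite}).

A positive answer to the next question, together with Theorem \ref{main-back}, would settle the conjecture for all the maps it concerns.

\begin{question}
Suppose that $\bigcup_m f^{-m}(f^m(x))$ is Zariski dense for a geometric generic point $x$ of $X$. Does some good reduction have a periodic point $o$ with $d(o)=n$?
\end{question}

\section{Preliminaries}

In this section and the next, the characteristic is arbitrary and $f$ is separable of degree $s$.

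\par\vskip 1pc
{\bf Terminology and notation.}
Replace $X$ by a smooth affine dense open subset. Choose dense open subsets $U,V\subseteq X$ such that $f:U\to V$ is finite \'etale. We apply $f$ only to points of $U$, and all preimages are taken in $U$.

\begin{definition}\label{def-model}
A {\it model} of $f$ consists of:
\begin{itemize}
\item[(1)] an infinite finitely generated subring $R\subseteq k$, smooth over $\Z$ or $\F_p$ according to the characteristic;
\item[(2)] a smooth affine $R$-scheme $\cX$ with geometrically irreducible fibres;
\item[(3)] a finite \'etale morphism $\cU\to\cV$ between fibrewise dense open subschemes of $\cX$, whose base change to $k$ is $f:U\to V$.
\end{itemize}
Its fibre $(\bar X,\bar f)$ at a maximal ideal $\mathfrak m$, with residue field $F=R/\mathfrak m$, is a {\it good reduction} of $f$. A {\it periodic point} of this reduction is a periodic point $o\in\bar X(F)$ with orbit in $\bar U$. Its {\it backward orbit} is the set $\bigcup_{m\ge0}\bar f^{-m}(o)$ of $\overline F$-points.
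\end{definition}

Models exist by spreading out. The orbit of a periodic point lies in $\bar V$ too. Replacing $R$ by an \'etale extension, we can replace $F$ by any finite extension.

\begin{lemma}\label{lem-per}(cf.~\cite{Am})
Let $W$ be a dense open subset of $\bar X$. After a finite extension of $F$, there is a periodic point in $W$.
\end{lemma}

\begin{proof}
Let $\mathrm{Fr}$ be the Frobenius endomorphism of $\bar X$ over $F$. By Hrushovski's theorem \cite[Theorem 0.1]{Va}, a geometrically irreducible correspondence on $\bar X$ with dominant projections meets the graph of $\mathrm{Fr}^m$ for all large $m$. So some $o\in(W\cap\bar U)(\overline F)$ satisfies $\bar f(o)=\mathrm{Fr}^m(o)$. Its orbit consists of conjugates of $o$, so it is periodic and lies in $\bar U$.
\end{proof}

Fix a good reduction and a periodic point $o$, of period $r$. Let $O$ be the ring of Witt vectors $W(F)$ in characteristic zero, and $F[[t]]$ in positive characteristic. Write $\mathfrak n$ for its maximal ideal, $E=\Frac O$ and $K=\Frac R$.

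There is an injective homomorphism $R\to O$ lifting $R\to F$. Indeed, the completion of $R$ at $\mathfrak m$ is a power series ring over $W(F)$, or a power series ring over $F$ in at least one variable. The zero set of a non-zero power series, with the variables ranging over $\mathfrak n$, is closed and nowhere dense. Since $R$ is countable, Baire's theorem gives a substitution which kills no non-zero element of $R$. We fix it, and extend it to an embedding of the algebraic closure $\overline K\subseteq k$ into $\overline E$.

The {\it residue disc} $\Delta\subseteq\cX(O)$ is the set of points reducing to $o$. The orbit of a point $y\in\Delta$ lies in $\cU\cap\cV$. We write $y_m=f^m(y)$.

\begin{lemma}\label{lem-hilbert}
Let $M\ge1$. Consider the points $y\in\Delta$ which are algebraic over $K$ and for which $f^M$ is finite \'etale over a neighbourhood of $y$ in $X$, with fibre $f^{-M}(y)$ connected over $K(y)$. These points are Zariski dense in $X_{\overline E}$.
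\end{lemma}

\begin{proof}
Choose $\rho:\cX\to\A^n_R$ \'etale at $o$ with $\rho(o)=0$. Over a dense open subset of $\A^n_K$, the maps $\rho$ and $\rho\circ f^M$ are finite \'etale covers with integral source. The field $K$ is infinite and finitely generated, hence Hilbertian. The points $a\in K^n$ of this open set with connected fibre $(\rho\circ f^M)^{-1}(a)$ therefore contain a separable Hilbert set. Such a set is dense for the topology of any non-trivial absolute value of $K$ (cf.~\cite[Chapter 9]{La}), and remains so after a hypersurface is removed. So the points $a$ of this kind in $\mathfrak n^{\oplus n}$ are Zariski dense in $\A^n$. By Hensel's lemma each of them is $\rho(y)$ for some $y\in\Delta$, and these points $y$ have the required properties.
\end{proof}

The next lemma is the standard interpolation of orbits. We denote by $O\langle t\rangle$ the ring of power series whose coefficients tend to zero.

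\begin{lemma}\label{lem-arc}(cf.~\cite{BGT}, \cite{Po})
Suppose $k$ has characteristic zero, and let $p$ be the characteristic of $F$. There is a positive multiple $N$ of $r$ with the following property. For every $y\in\Delta$ there is a morphism $\gamma:\Spec O\langle t\rangle\to\cX_O$ such that $\gamma(m)=y_{Nm}$ for all integers $m\ge0$, and $\gamma$ is constant with value $o$ modulo $p$.
\end{lemma}

\begin{proof}
In formal coordinates at $o$, the map $f^r$ is given by $G\in O[[x_1,\dots,x_n]]^n$, with $G(0)\equiv0\pmod p$ and invertible Jacobian matrix. Then $G(pz)/p$ has entries in $O\langle z\rangle$ and is an invertible affine map modulo $p$. So one of its iterates is the identity modulo $p$. The $p$-th iterate $G'$ of that one is the identity modulo $p^2$. It represents $f^N$ for some $N$. By \cite[Theorem 1]{Po} there is $\Phi\in O\langle z,t\rangle^n$ with $\Phi(z,m)=G'^m(z)$ for all $m\ge0$. If $y$ has coordinates $pz_0$, define $\gamma$ by $x=p\,\Phi(z_0,t)$.
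\end{proof}

\begin{lemma}\label{lem-irred}
Let $\pi:W\to T$ be a finite \'etale cover of an integral scheme of finite type over a field. Suppose that the fibre over some smooth rational point of $T$ is connected. Then $W$ is irreducible.
\end{lemma}

\begin{proof}
Every component of $W$ maps onto $T$, so it contains the only point of that fibre. Since $W$ is smooth at this point, there is just one component.
\end{proof}

\section{Totally invariant orbit closures and proof of Theorem \ref{main-total}}

We keep the notation of Section 2. Let $y\in\Delta$ be algebraic over $K$, let $L=K(y)\subseteq E$, and let $Z(y)$ be the Zariski closure of the orbit of $y$. As it is the closure of a set of $L$-points, $Z(y)$ is geometrically reduced and each of its geometric components is defined over $L$.

\begin{lemma}\label{lem-cycle}
All components of $Z(y)$ meet $U\cap V$, and $f$ permutes them cyclically. Every $y_j$ is a smooth point of $Z(y)$.
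\end{lemma}

\begin{proof}
Write $Z=Z(y)$. Every component contains a point of the orbit, so it meets $U\cap V$.

Since $f^r$ is \'etale at $o$, it permutes the finite set of $O/\mathfrak n^j$-points reducing to $o$, for each $j$. Hence $y$ is an $\mathfrak n$-adic limit of points $y_m$ with $m\ge1$. So $f(Z\cap U)$ is dense in $Z$, and $f$ induces a permutation of the components. The images of a component through $y$ cover the orbit, so this permutation is a single cycle. In particular $Z$ has pure dimension.

For $m\ge j$, the differential of $f^{m-j}$ embeds the tangent space $T_{y_j}Z$ into $T_{y_m}Z$. Every tail of the orbit is dense in $Z$, so some such $y_m$ is a smooth point. Thus $\dim T_{y_j}Z\le\dim Z$, and $y_j$ is smooth.
\end{proof}

Let $Z_j$ be the unique component through $y_j$. It depends only on $j$ modulo the number of components, so $Z_i$ is defined for all $i\in\Z$. We always have $Z_{i-1}\cap U\subseteq f^{-1}(Z_i\cap V)$. Call the index $i$ {\it full} if equality holds. This is equivalent to the irreducibility of $f^{-1}(Z_i\cap V)$, over $L$ or over any extension of $L$. It is also equivalent to $Z_{i-1}\dashrightarrow Z_i$ having degree $s$. If every index is full, then $Z(y)$ is totally invariant.

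\begin{lemma}\label{lem-full}
If $y$ is as in Lemma \ref{lem-hilbert}, then the indices $0,-1,\dots,1-M$ are full.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem-cycle} and \ref{lem-irred}, the preimage under $f^M$ of a small neighbourhood of $y$ in $Z_0$ is irreducible over $L$. It contains the generic point of $Z_{-M}$. So $Z_{-M}\dashrightarrow Z_0$ has degree $s^M$. This map is a composition of $M$ maps of degree at most $s$, and each of them must have degree $s$.
\end{proof}

\begin{proposition}\label{prop-total}
Assume that $k$ has characteristic zero, or that $o=\bar f^{\ell}(w)$ is the fixed point in Theorem \ref{main-total}(2). Then the set $S$ of points $y\in\Delta$, algebraic over $K$, with $Z(y)$ totally invariant is Zariski dense in $X_{\overline E}$.
\end{proposition}

\begin{proof}
Suppose first that the characteristic is zero. Take $N$ from Lemma \ref{lem-arc}, and then take $y$ from Lemma \ref{lem-hilbert} with $M=N$. A non-zero element of $O\langle t\rangle$ has finitely many zeros in $O$. So the ideal of the set $\{y_{Nm}\}_{m\ge0}$ in $X_E$ is the kernel of $\gamma^*$, which is prime. The closure of this set is thus irreducible. It contains $y$, so it lies in $Z_0$. Hence $Z_N=Z_0$. By Lemma \ref{lem-full}, $N$ consecutive indices are full, and so all are.

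In the second case, take $y$ from Lemma \ref{lem-hilbert} with $M=\ell$. By Lemma \ref{lem-full} and descending induction, it suffices to prove the following claim: if $i,i-1,\dots,i-\ell+1$ are full, then so is $i-\ell$.

Choose $j\ge0$ with $Z_j=Z_i$. As $o$ is fixed, $y_j$ reduces to $o$. By Hensel's lemma there is $z\in\cX(O)$ reducing to $w$ with $f^{\ell}(z)=y_j$. By the assumption of the claim, $Z_{i-\ell}$ agrees near $z$ with the preimage of $Z_i$ under the \'etale map $f^{\ell}$. So $z$ is a smooth $E$-point of $Z_{i-\ell}\cap V$. The scheme $f^{-1}(z)$ is finite \'etale over $O$ with connected special fibre, so its generic fibre is connected. By Lemma \ref{lem-irred}, $f^{-1}(Z_{i-\ell}\cap V)$ is irreducible over $E$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-total}]
In case (1), take any good reduction and a periodic point given by Lemma \ref{lem-per}. In case (2), take $o=\bar f^{\ell}(w)$. The points of the set $S$ in Proposition \ref{prop-total} lie in $X(\overline K)\subseteq X(k)$, and have the required property.
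\end{proof}

\section{Backward orbits and proof of Theorem \ref{main-back}}

Throughout this section the characteristic is zero. We keep $o$, $\Delta$, $N$ and $S$, and put $d=d(o)$. Let $B$ be the backward orbit of $o$, let $O'=W(\overline F)$, and let $E'=\Frac O'$. We regard $\cX$ as an $O'$-scheme.

Let $O''$ be the ring of integers of a finite extension of $E'$, and let $x\in\cX(O'')$ reduce to $o$. For each $m\ge0$ and each $\beta\in\bar f^{-m}(o)$, Hensel's lemma gives a unique $O''$-point of $f^{-m}(x)$ reducing to $\beta$. Denote by $B(x)$ the set of all these points.

\begin{lemma}\label{lem-dim}
The Zariski closure of $B(x)$ in the generic fibre has dimension at least $d$. It is contained in every totally invariant closed subset through $x$.
\end{lemma}

\begin{proof}
The closure of $B(x)$ in $\cX_{O''}$ is flat over $O''$, and its special fibre contains $B$. The dimension of the special fibre is at most that of the generic fibre, which gives the first assertion. The second follows from the definition of total invariance.
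\end{proof}

Thus $\dim Z(y)\ge d$ for every $y\in S$. The next proposition shows that equality is rare.

\begin{proposition}\label{prop-finite}
Suppose that $o$ is isolated. Then only finitely many of the sets $Z(y)$ with $y\in S$ have dimension $d$.
\end{proposition}

\begin{proof}
Let $y\in S$ be such that $Z=Z(y)$ has dimension $d$. Let $\cZ$ be the reduced closure of $Z_{E'}$ in $\cX$, and let $\nu:\cN\to\cZ$ be the normalization, which is a finite morphism. The scheme $f^{-1}(\cZ\cap\cV)$ is \'etale over $\cZ$, so it is reduced and flat over $O'$. Its generic fibre is $Z\cap U$. Hence it equals $\cZ\cap\cU$. Normalization commutes with \'etale base change, so $f$ induces an \'etale morphism
$$\nu^{-1}(\cZ\cap\cU)\longrightarrow\nu^{-1}(\cZ\cap\cV),$$
which we still call $f$. The points of the orbit of $y$ and the points of $B(y)$ are smooth points of $Z$. Each of them therefore lifts uniquely to a section of $\cN\to\Spec O'$. Let $z$ be the closed point of the lift of $y$.

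{\it Step 1: $\cN$ is smooth over $O'$ at $z$.}
The closed points of the lifts of the elements of $B(y)$ map onto $B$. So their closure has dimension at least $d$. On the other hand $\cN$ is normal of dimension $d+1$, so its non-regular locus meets the special fibre in dimension at most $d-1$. Hence one of these sections passes through a regular closed point of $\cN$.

The element $p$ is not in the square of the maximal ideal at that point, since it is not so after restriction to the section. The special fibre is therefore regular there, and $\cN$ is smooth over $O'$ there. An iterate of the \'etale morphism $f$ carries this point to $z$, so $\cN$ is smooth at $z$. We may write
$$\widehat{\cO}_{\cN,z}=O'[[t_1,\dots,t_d]].$$

{\it Step 2: $f^N(z)=z$.}
Consider the morphism $\gamma:\Spec O'\langle t\rangle\to\cX$ of Lemma \ref{lem-arc}. It factors through $\cZ$, because $\gamma(m)$ lies in $\cZ$ for all $m\ge0$. It sends the generic point into the smooth locus of $Z$, because $\gamma(0)=y$ lies in that locus. Since $O'\langle t\rangle$ is a normal domain and $\nu$ is finite, $\gamma$ lifts to $\cN$. Modulo $p$, the lift maps $\A^1_{\overline F}$ into the finite set $\nu^{-1}(o)$, so it is constant. Its values at $t=0$ and $t=1$ are $z$ and $f^N(z)$.

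{\it Step 3: $Z$ contains a fixed point of $f^N$ reducing to $o$.}
By Step 2, $f^N$ acts on $\widehat{\cO}_{\cN,z}$. Put
$$C=O'[[t_1,\dots,t_d]]\big/\big((f^N)^*t_1-t_1,\ \dots,\ (f^N)^*t_d-t_d\big).$$
Then $\dim C\ge1$. The morphism $\Spec C\to\cX$ factors through the fixed scheme of $f^N$. As $o$ is isolated and $\nu$ is finite, $C/pC$ is Artinian. So $C$ is finite over $O'$ and $C[1/p]\ne0$. This gives a fixed point $x\in\cZ(O'')$ of $f^N$ reducing to $o$, with $O''$ the ring of integers of a finite extension of $E'$.

{\it Step 4: conclusion.}
The completed local ring at $o$ of the fixed scheme of $f^N$ in $\cX$ is finite over $O'$. So there are only finitely many possibilities for the point $x$, independently of $y$. By Lemma \ref{lem-dim}, the closure of $B(x)$ lies in $Z$ and has dimension $d$. It therefore shares a component with $Z$. By Lemma \ref{lem-cycle}, any one component of $Z$ determines $Z$. Hence there are finitely many possibilities for $Z$.
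\end{proof}

We need the following result on hypersurfaces. In it, a hypersurface is a closed subset of pure codimension one.

\begin{theorem}\label{thm-cantat}(cf.~\cite{Ca}, \cite{BMT})
Let $f$ be a dominant rational self-map of a variety over an algebraically closed field of characteristic zero. If infinitely many hypersurfaces are equal to their strict inverse images under $f$, then $f$ leaves a non-constant rational function invariant.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main-back}]
By Proposition \ref{prop-total} the set $S$ is Zariski dense, and by Lemma \ref{lem-dim} we have $\dim Z(y)\ge d$ for $y\in S$. This gives (1).

Under the assumptions of (2), Proposition \ref{prop-finite} shows that the points $y\in S$ with $\dim Z(y)=d$ lie in a proper closed subset. The other points of $S$ are Zariski dense, which gives (2).

Under the assumptions of (3), we have thus found a Zariski dense set of $y\in S$ with $\dim Z(y)\ge n-1$. If none of them has a dense orbit, then the sets $Z(y)$ are totally invariant hypersurfaces with dense union, so there are infinitely many of them. Now (3) follows from Theorem \ref{thm-cantat}.
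\end{proof}

\section{Proof of Corollary \ref{main-cor} and Theorem \ref{main-henon}}

\begin{proof}[Proof of Corollary \ref{main-cor}]
For (1), let $X$ again denote the projective variety. Theorem \ref{main-total} gives a totally invariant orbit closure. Let $T$ be the closure in $X$ of one of its components, and let $c$ be its codimension. For infinitely many $m$, the map $f^m$ sends $T$ onto itself with degree $s^m$.

Choose a very ample $H$ and a rational $\varepsilon>0$ such that $f^*H-(1+\varepsilon)H$ is ample. Put $H_m=(f^m)^*H$, so that $H_m-(1+\varepsilon)^mH$ is nef. For some $a$, the subvariety $T$ is a component of a proper intersection of $c$ members of $|aH|$. For $m$ as above we get
$$s^m\,(H^{n-c}\cdot T)=H_m^{n-c}\cdot T\le a^c\,(H_m^{n-c}\cdot H^c)\le a^c(1+\varepsilon)^{-mc}\,s^m\,H^n .$$
Letting $m\to\infty$ gives $c=0$.

For (2), let $B$ be the backward orbit of $o$ and $\Sigma$ its reduced closure, which is defined over $F$. We have $B=\bar f^{-1}(B\cap\bar V)$. Since $\bar f$ is \'etale, hence open, it follows that $\Sigma\cap\bar U=\bar f^{-1}(\Sigma\cap\bar V)$ as schemes. So $\Sigma$ has isomorphic completed local rings at all points of $B$. As $B$ is dense in $\Sigma$, we see that $\Sigma$ is smooth of dimension $d(o)$ at $o$. Moreover $d(o)\ge1$ because $B$ is infinite.

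The tangent space $T_o\Sigma$ is thus a non-zero $F$-subspace of $T_o\bar X$ which is stable under $d_o(\bar f^r)$. By the irreducibility assumption, $d(o)=n$. We conclude by Theorem \ref{main-back}(1).
\end{proof}

Backward orbits in our sense only use paths that stay in a given open set. The next lemma shows that for a polarized endomorphism most paths do so.

\begin{lemma}\label{lem-count}
Let $g$ be a $q$-polarized endomorphism of a projective variety $Y$ of dimension $e\ge1$ over any algebraically closed field. Let $V_Y$ be a dense open subset over which $g$ is \'etale. For $b\in Y$, put $B_0=\{b\}$ and $B_{m+1}=g^{-1}(B_m\cap V_Y)$. Then $\bigcup_mB_m$ is Zariski dense for all $b$ in a dense open subset of $Y$.
\end{lemma}

\begin{proof}
Let $H$ be very ample with $g^*H\sim qH$, and let $D\in|aH|$. We can choose $e-1$ members of $|H|$ through $b$ whose intersection with $g^m(D)$ is finite. Pulling them back by $g^m$ and intersecting with $D$ gives
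\begin{equation}\label{eq-bezout}
\#\big(D\cap g^{-m}(b)\big)\le a\,(H^e)\,q^{m(e-1)} .
\end{equation}
Fix $D$ containing $Y\setminus V_Y$, and fix $M$ with $a(H^e)\sum_{m>M}q^{-m}\le\frac12$. Let $b$ lie outside $g^m(D)$ for $0\le m\le M$. Then $B_m\cap D$ is empty for $m\le M$, and for all $m$ we have
$$\#B_{m+1}\ge q^e\big(\#B_m-\#(B_m\cap D)\big).$$
By \eqref{eq-bezout}, $\#B_m\ge\frac12q^{me}$ for all $m$. Applying \eqref{eq-bezout} to an arbitrary member of any $|a'H|$, we see that no such member contains all the $B_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-henon}]
Choose a smooth affine dense open subset $Y_0\subseteq Y$ on which the coefficients of the factors \eqref{eq-henon} of $h$ are regular, and on which each $a$ and the leading coefficient of each $P$ are units. Choose a dense open $V_Y\subseteq Y_0$ over which $g$ is \'etale and such that $U_Y=g^{-1}(V_Y)$ lies in $Y_0$. Put
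$$X=Y_0\times\A^2,\qquad U=U_Y\times\A^2,\qquad V=V_Y\times\A^2 .$$
Then $f:U\to V$ is finite \'etale, and it is the base change of $g:U_Y\to V_Y$. Spread out all these data, together with $Y$ and its polarization, and take a good reduction in which they keep their properties.

By Lemmas \ref{lem-per} and \ref{lem-count}, there is a periodic point $o$ whose backward orbit projects onto a dense subset of $\bar Y$. So $d(o)\ge\dim Y=n-2$.

We claim that $o$ is isolated. The polarized endomorphism $\bar g^m$ fixes no curve pointwise, so it has finitely many fixed points. Over each of them at which $\bar f^m$ is defined, $\bar f^m$ acts as a composition of, say, $j$ maps of the form \eqref{eq-henon}. Its fixed points correspond to the solutions of the system
$$P_i(v_i)=v_{i+1}+a_iv_{i-1},\qquad i\in\Z/j\Z .$$
The terms of highest degree in these equations are non-zero multiples of the powers $v_i^{\deg P_i}$, so there are finitely many solutions. This proves the claim.

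By Theorem \ref{main-back}(3), it remains to show that every $f$-invariant rational function $\varphi$ is constant. Suppose that $\varphi\notin k(Y)$. Over an algebraic closure of $k(Y)$, choose generic points $b_i$ of $Y$ for $i\in\Z$ with $g(b_i)=b_{i+1}$. Let $C_0\subseteq\A^2$ be a component of a general level curve of $\varphi(b_0,\cdot)$. Its forward and backward images $C_i$ are components of level curves of $\varphi(b_i,\cdot)$. They are isomorphic to $C_0$ and have bounded degree.

Take a branch of $C_0$ at infinity, and let $\alpha$ and $\beta$ be the pole orders of $u$ and $v$ along it. Then $\max(\alpha,\beta)>0$. If $\beta\ge\alpha$, a map \eqref{eq-henon} replaces $(\alpha,\beta)$ by $(\beta,\beta\deg P)$, so the pole orders on $C_i$ are unbounded as $i\to+\infty$. If $\alpha>\beta$, the inverse of such a map replaces $(\alpha,\beta)$ by $(\alpha\deg P,\alpha)$, so they are unbounded as $i\to-\infty$. Both cases contradict the bound on the degrees.

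Hence $\varphi$ is a $g$-invariant element of $k(Y)$. By Corollary \ref{main-cor}(1), $g$ has a Zariski dense orbit, so $\varphi$ is constant.
\end{proof}

\end{document}
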